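\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\de}{\delta}
\newcommand{\la}{\lambda}
\newcommand{\ls}{\lesssim}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\QS}{\mathcal{QS}}
\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Full dimension under quasisymmetric mappings]{On the spaces where quasisymmetric mappings preserve full dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
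We characterize the compact Ahlfors $Q$-regular spaces, $Q>1$, on which every quasisymmetric mapping onto a $Q$-regular space sends sets of Hausdorff dimension $Q$ to sets of dimension $Q$, as in the theorem of Gehring and V\"ais\"al\"a. The criterion asks that conformal capacity, measured at finite resolution, be bounded below at most scales. When it fails, a set of dimension $Q$ can be compressed to arbitrarily small dimension. We also prove that the sets which such a mapping can make null are, up to null sets, exactly the purely $1$-unrectifiable ones, and that Gehring's higher integrability theorem holds as soon as every ball contains a curve family of definite conformal modulus. No Poincar\'e inequality or connectivity is assumed. As an application, a self-similar space satisfies the Gehring--V\"ais\"al\"a theorem if and only if its dimension equals its Ahlfors regular conformal dimension.
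\end{abstract}

\maketitle

\section{Introduction}
Quasisymmetric mappings carry quasiconformal geometry from Euclidean domains to metric spaces. They arise as boundary values of quasi-isometries of hyperbolic groups, as conjugacies of expanding dynamical systems, and as the admissible changes of metric in the definition of conformal dimension. On $\R^n$, $n\geq 2$, they have two properties that their definition does not suggest: they preserve sets of measure zero, and they preserve sets of Hausdorff dimension $n$. Both follow from Gehring's higher integrability theorem \cite{Geh}. The second is the theorem of Gehring--V\"ais\"al\"a \cite{GV}, which started the study of dimension distortion; see \cite{Kau} and the survey \cite{TysSurvey}. On the line both properties fail. Beurling--Ahlfors \cite{BA} found singular quasisymmetric mappings, and Tukia \cite{Tuk} compressed sets of full measure to arbitrarily small dimension.

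It is natural to ask which metric spaces behave like $\R^n$ in this respect, and which behave like the line. Heinonen--Koskela \cite{HK} extended Gehring's theorem to mappings between Ahlfors $Q$-regular spaces whose source supports a $p$-Poincar\'e inequality with $p<Q$, and the theorem of Keith--Zhong \cite{KZ} allows $p=Q$. The resulting bounds were obtained for the Hausdorff dimension by Balogh--Tyson--Wildrick \cite{BTW}, and for the Minkowski and intermediate dimensions by Chrontsios-Garitsis \cite{CG} and Alvarado--Chrontsios-Garitsis \cite[Corollary~1.2]{AC}. The regularity of the target cannot be dropped, by work of Romney \cite{Rom} and Qiu--Wang \cite{QW}. The Poincar\'e inequality, however, is only a sufficient condition. For instance, Semmes \cite{Sem} proved that quasisymmetric mappings between arbitrary subsets of $\R^n$, $n\geq2$, preserve null sets. In this paper we find the necessary and sufficient conditions, both for dimension and for measure.

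Throughout, $Q>1$ and $(X,d,\mu)$ is a compact Ahlfors $Q$-regular space of diameter one. We write $\QS(X)$ for the class of quasisymmetric homeomorphisms of $X$ onto $Q$-regular spaces. Let $|u|_{1,B}$ denote the Lipschitz constant of a function $u$ on a set $B$. The \emph{conformal capacity at resolution $\de$} is
\begin{equation}\label{eq:cap}
\capa_\de(x,r):=\inf_u\int_X |u|_{1,B(y,\de)}^Q\,d\mu(y),
\end{equation}
where $u:X\to[0,1]$ is Lipschitz, equals $1$ on $\overline B(x,r)$, and vanishes outside $B(x,2r)$. This quantity decreases with $\de$ and dominates the $Q$-modulus of the curves that cross the annulus. For $c,t>0$ and $M\in\N$ set
\[
S(c,M,t):=\Big\{x\in X:\ \limsup_{n\to\infty}\frac{\#\{1\leq j\leq n:\ \capa_{2^{-j-M}}(x,2^{-j})<c\}}{n}>t\Big\}.
\]
These are the points at which $X$ is \emph{thin} on a definite proportion of the scales.

\begin{theorem}\label{thm:dim}
The following are equivalent.
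\begin{enumerate}
\item[(i)] If $f\in\QS(X)$ and $E\subset X$ has $\dim_HE=Q$, then $\dim_Hf(E)=Q$.
\item[(ii)] There is $c>0$ such that $\dim_HS(c,M,t)<Q$ for all $M\in\N$ and $t>0$.
\end{enumerate}
If they fail, then for every $\eps>0$ there are $f\in\QS(X)$ and a Borel set $E$ with $\dim_HE=Q$ and $\dim_Hf(E)\leq\eps$. All of this remains true when $\dim_HE=Q$ is replaced by $\mu(E)>0$, and $\dim_HS(c,M,t)<Q$ by $\mu(S(c,M,t))=0$.
\end{theorem}

Thus there is no intermediate behavior: every regular space satisfies either the theorem of Gehring--V\"ais\"al\"a or an analogue of that of Tukia. For sets that avoid the thin points we prove quantitative bounds in both directions (Theorem~\ref{thm:quant}). The criterion holds in some totally disconnected spaces (Remark~\ref{rem:example}). The corresponding question for measure has a different answer.

\begin{theorem}\label{thm:meas}
For a Borel set $E\subset X$ the following are equivalent.
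\begin{enumerate}
\item[(i)] There are $f\in\QS(X)$ and a $\mu$-null set $Z$ with $\cH^Q(f(E\setminus Z))=0$.
\item[(ii)] $E$ is the union of a purely $1$-unrectifiable set and a $\mu$-null set.
\end{enumerate}
In particular, every $f\in\QS(X)$ sends sets of positive measure to sets of positive measure if and only if every purely $1$-unrectifiable Borel subset of $X$ is null.
\end{theorem}

The last property of $f$ is Lusin's condition $N^{-1}$. It is the hypothesis under which Bishop--Hakobyan--Williams \cite[Theorem~1.2]{BHW} show that $f$ preserves the dimension of almost every Ahlfors regular subset, and Theorem~\ref{thm:meas} says exactly when it is automatic. If $X$ is uniformly far from thin, we obtain Gehring's theorem in full.

\begin{theorem}\label{thm:gehring}
Suppose that there is $c>0$ such that every ball $B(x,r)$, $r\leq 1$, contains a family of curves of diameter at least $cr$ whose $Q$-modulus is at least $c$. Let $f:X\to Y$ belong to $\QS(X)$, and set $\nu(E):=\cH^Q(f(E))$. Then there are $C,\beta>0$ and $p>Q$ such that the following hold.
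\begin{enumerate}
\item[(i)] For every ball $B$ of radius at most one and every Borel set $E\subset B$ we have $\nu(E)/\nu(B)\leq C(\mu(E)/\mu(B))^\beta$, and likewise with $\mu$ and $\nu$ interchanged.
\item[(ii)] Both $f$ and $f^{-1}$ belong to the Haj\l asz--Sobolev class $\dot M^{1,p}$.
\item[(iii)] Let $\dim$ be the Hausdorff, the upper Minkowski, or an upper intermediate dimension. If $E\subset X$ and $d_E=\dim E$, then
\begin{equation}\label{eq:GV}
\frac{(p-Q)d_E}{p-d_E}\leq\dim f(E)\leq\frac{p\,d_E}{p-Q+d_E}.
\end{equation}
\end{enumerate}
\end{theorem}

Hence, on compact spaces, the Poincar\'e inequality in \cite[Corollary~1.2(ii)]{AC} can be replaced by a condition which does not ask that any two prescribed sets be joined by curves. The condition holds in Loewner spaces and in all products $Z\times[0,1]$ with $Z$ regular, and it is quasisymmetrically invariant by \cite{Tys}. If the modulus bound is assumed for an exponent smaller than $Q$, then (i) follows from Gehring's classical argument; compare \cite{DS90}, \cite[Section~7]{HK} and \cite{KM}. The point of Theorem~\ref{thm:gehring} is the conformal exponent, at which that argument gives nothing.

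Call $X$ \emph{self-similar} if there are $r_0,L>0$ such that, for all $x,y\in X$ and $r,s\leq r_0$, the space $(B(x,r),d/r)$ has an $L$-bi-Lipschitz embedding into $(B(y,s),d/s)$. The Sierpi\'nski carpet and visual boundaries of hyperbolic groups are examples. Let $\dim_{AR}X$ be the Ahlfors regular conformal dimension.

\begin{corollary}\label{cor:ss}
~
\begin{enumerate}
\item[(i)] If $X$ is self-similar and $\dim_{AR}X=Q$, then the conclusions of Theorem~\ref{thm:gehring} hold for every $f\in\QS(X)$. In particular, all regular metrics that attain the conformal dimension have the same null sets.
\item[(ii)] If $\dim_{AR}X<Q$, then for every $\eps>0$ there are $f\in\QS(X)$ and a Borel set $E$ with $\dim_H(X\setminus E)<Q$ and $\dim_Hf(E)\leq\eps$.
\end{enumerate}
\end{corollary}

Part (i) rests on the theorem of Keith--Laakso \cite{KL}, and could also be reached by combining their work with the classical argument just mentioned. Several other ideas below have a history. Metric doubling measures are due to David--Semmes \cite{DS90,DS97}. Averaging test functions over many levels of a maximal function, as in Proposition~\ref{prop:piece}, is an idea from \cite{KZ}. Changing a metric where a discrete modulus is small goes back to \cite{KL} and Carrasco Piaggio \cite{CP}. Those constructions use that the modulus is small at all places and scales, whereas ours must leave the other scales untouched and keep the dimension equal to $Q$. Lemma~\ref{lem:width} is a simple relative of Bate's perturbation theorem \cite{Bate}.

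Section~\ref{sec:back} collects definitions and two lemmas on chains. In Section~\ref{sec:thick} we bound the distortion at scales that are not thin and prove Theorem~\ref{thm:gehring}. Section~\ref{sec:thin} contains the construction of compressing mappings and the proof of Theorem~\ref{thm:dim}. Theorem~\ref{thm:meas} is proved in Section~\ref{sec:meas}, and Corollary~\ref{cor:ss} in Section~\ref{sec:ss}.

\section{Background}\label{sec:back}

\subsection{Metric spaces and dimensions}
We write $A\ls B$ if $A\leq CB$ for a constant $C$ whose dependence is specified in context, and $A\simeq B$ if $A\ls B\ls A$. Balls $B(x,r)$ are open, $\overline B(x,r)=\{y:d(x,y)\leq r\}$, and $\la B(x,r)=B(x,\la r)$. For a measure $m$ we abbreviate $m(x,r):=m(B(x,r))$. That $X$ is \emph{$Q$-regular} means
\[
C_A^{-1}r^Q\leq\mu(x,r)\leq C_Ar^Q,\qquad x\in X,\ 0<r\leq1 .
\]
Then $\mu\simeq\cH^Q$ and $X$ is uniformly perfect. Target spaces are also rescaled to have diameter one. The number $\dim_{AR}X$ is the infimum of those $Q'$ for which $X$ is quasisymmetric to a $Q'$-regular space. A \emph{$\de$-net} of a set is a maximal $\de$-separated subset. We use the $5r$-covering lemma, the Lebesgue differentiation theorem and the basic properties of modulus as in \cite{Hei}. For the Minkowski and intermediate dimensions we refer to \cite[Section~2]{AC}.

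A set $E\subset X$ is \emph{purely $1$-unrectifiable} if $\cH^1(E\cap\gamma(K))=0$ for all compact $K\subset\R$ and all Lipschitz $\gamma:K\to X$. By \cite[Lemma~4]{Kir} and the area formula proved there, a Borel set $E$ without this property contains the image of a compact set $K\subset\R$ of Lebesgue measure $|K|>0$ under a map $\gamma$ with
\begin{equation}\label{eq:frag}
|t-t'|\leq d(\gamma(t),\gamma(t'))\leq2|t-t'|,\qquad t,t'\in K.
\end{equation}

\subsection{Mappings between metric spaces}
A homeomorphism $f:X\to Y$ is \emph{quasisymmetric} if there is a homeomorphism $\eta$ of $[0,\infty)$ such that
\[
\frac{d_Y(f(x),f(y))}{d_Y(f(x),f(z))}\leq\eta\Big(\frac{d(x,y)}{d(x,z)}\Big)
\]
for distinct $x,y,z$. It belongs to $\dot M^{1,p}$ if there is $g\in L^p(\mu)$ with $d_Y(f(x),f(y))\leq d(x,y)(g(x)+g(y))$ outside a null set.

\begin{definition}
A finite Borel measure $m$ on $X$ is a \emph{metric doubling measure} if there is a metric $d_m$ on $X$ such that
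\[
0<m(x,2r)\ls m(x,r)\qquad\text{and}\qquad d_m(x,y)\simeq m(x,d(x,y))^{1/Q}
\]
for all $x,y\in X$ and $r>0$.
\end{definition}

The measure $\mu$ is an example, with $d_\mu=d$. If $f\in\QS(X)$, then $\nu=\cH^Q(f(\cdot))$ is another, with $d_\nu(x,y)=d_Y(f(x),f(y))$. Indeed, $f(B(x,d(x,y)))$ lies between two balls centered at $f(x)$ with radii comparable to $d_\nu(x,y)$. Since $X$ is uniformly perfect, each metric doubling measure satisfies
\begin{equation}\label{eq:rev}
m(x,s)\ls(s/r)^\alpha m(x,r),\qquad0<s\leq r\leq1,
\end{equation}
for some $\alpha>0$; see \cite[Exercise~13.1]{Hei}.

\begin{lemma}\label{lem:chain}
Let $m$ be a metric doubling measure. Suppose that $x_0,\dots,x_l$ satisfy $d(x_{i-1},x_i)\leq6\de$ and are covered by balls $B_j$ of radius at least $\de$. Then
\[
m(x_0,d(x_0,x_l))^{1/Q}\ls\sum_jm(B_j)^{1/Q}.
\]
\end{lemma}

\begin{proof}
If $x_i\in B_j$, then $x_{i+1}\in7B_j$. Starting at $x_0$, pick a ball $B_j$ containing the current point. Move to $x_l$ if it lies in $B_j$, and otherwise to the successor of the last $x_i$ in $B_j$. No ball is picked twice, and the move has $d_m$-length $\ls m(B_j)^{1/Q}$. The triangle inequality for $d_m$ gives the claim.
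\end{proof}

Let $\de\leq r/32$ and let $V$ be a $\de$-net of $X$. A \emph{crossing} of $B(x,2r)$ is a sequence of distinct points of $V\cap B(x,2r)$, with consecutive distances at most $6\de$, whose endpoints are at distance at least $r/4$.

\begin{lemma}\label{lem:net}
If $\rho:V\to[0,\infty)$ satisfies $\sum_{v\in\gamma}\rho(v)\geq1$ for every crossing $\gamma$ of $B(x,2r)$, then $\capa_\de(x,r)\ls\sum_v\rho(v)^Q$.
\end{lemma}

\begin{proof}
For $v\in V$ let $U(v)$ be the minimum of $1$ and $\inf\sum_{i=1}^l\rho(v_i)$. The infimum is over all sequences $v_0,\dots,v_l=v$ in $V$ with steps at most $6\de$ and $v_0\notin B(x,7r/4)$. Then $U=0$ outside $B(x,7r/4)$. If $v\in B(x,5r/4)$, the part of such a sequence after its last point outside $B(x,7r/4)$ becomes a crossing when loops are erased, so $U(v)=1$. Moreover, $|U(v)-U(v')|\leq\rho(v)+\rho(v')$ if $d(v,v')\leq6\de$.

Let $\{\varphi_v\}$ be a partition of unity by $C/\de$-Lipschitz functions that vanish outside $B(v,2\de)$. Then $u=\sum_vU(v)\varphi_v$ is admissible in \eqref{eq:cap}, and $|u|_{1,B(y,\de)}\ls\de^{-1}\sum_{v\in B(y,3\de)}\rho(v)$. The last sum has a bounded number of terms, so integration completes the proof.
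\end{proof}

\section{Dimension distortion at thick scales}\label{sec:thick}

Fix two metric doubling measures $m_1,m_2$ and set
\[
h_n(y):=\log_2\frac{m_1(y,2^{-n})}{m_2(y,2^{-n})},\qquad n\geq0.
\]
They will be $\mu$ and $\nu$, in either order. By doubling there is $A>0$ with $|h_n-h_{n-1}|\leq A$, and $|h_n(y)-h_n(y')|\leq C(\la)$ whenever $d(y,y')\leq\la2^{-n}$. In this section constants may depend on $Q$, $C_A$, the constants of $m_1,m_2$, and the numbers $c,L,\Lambda$ below, but never on $M$. The argument has three steps.
\begin{itemize}
\item If an annulus has definite capacity, then $h_n$ cannot grow on a definite portion of the surrounding ball, however many scales are involved.
\item This gives an inequality of John--Nirenberg type, once $h_n$ is discounted by the number of thin scales.
\item H\"older's inequality turns the resulting moment bound into dimension bounds.
\end{itemize}

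\begin{proposition}\label{prop:piece}
Let $r=2^{-n}$ and $\de=2^{-n-M}$ with $M\geq5$. If $\capa_\de(x,r)\geq c$, then there is a Borel set $P\subset B(x,3r)$ with $m_1(P)\gtrsim m_1(x,r)$ such that
\[
h_j(y)\leq h_n(x)+C\qquad\text{for all }y\in P\text{ and }n\leq j\leq n+M.
\]
\end{proposition}

\begin{proof}
Normalize $m_1(x,r)=m_2(x,r)=1$, so that $h_n(x)=0$. Let $N\in\N$, to be chosen at the end, let $V$ be a $\de$-net of $X$, and set $V'=V\cap B(x,2r)$. Define
\[
F:=\Big\{v\in V':\max_{n\leq j\leq n+M}h_j(v)\leq N\Big\},\qquad P:=\bigcup_{v\in F}B(v,\de/2).
\]
For $v\in V'\setminus F$ and $1\leq k\leq N$, let $j\geq n$ be the first index with $h_j(v)>k$, and put $B_k(v):=B(v,2^{-j})$. Then
\begin{equation}\label{eq:stop}
m_1(B_k(v))\simeq2^km_2(B_k(v)).
\end{equation}
Let $U_k$ be the union of the balls $B_k(v)$. Choose disjoint balls $B_i$ among them such that the $5B_i$ cover $U_k$. The disjoint balls $B(v,\de/2)$, $v\in V\cap U_k$, lie in $\bigcup_i6B_i$, while $B_i\subset B(x,3r)$. Hence
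\begin{equation}\label{eq:weak}
\sum_{v\in V\cap U_k}m_2(v,\de)\ls\sum_im_2(B_i)\ls2^{-k}\sum_im_1(B_i)\ls2^{-k}.
\end{equation}

Let $\gamma$ be a crossing of $B(x,2r)$. If $v\in\gamma$ and $\de\leq s\leq r$, then
\begin{equation}\label{eq:local}
m_2(v,s)^{1/Q}\ls\sum_{w\in\gamma\cap B(v,s)}m_2(w,\de)^{1/Q}.
\end{equation}
For $s\leq8\de$ the term $w=v$ suffices. For $s>8\de$, one endpoint of $\gamma$ is at distance at least $s/8$ from $v$. Follow $\gamma$ from $v$ toward it until the distance from $v$ first reaches $s/8$. This part of $\gamma$ lies in $B(v,s)$, and Lemma~\ref{lem:chain} gives \eqref{eq:local}.

Now fix $k$. Among the balls $B_k(v)$ with $v\in\gamma\setminus F$ choose disjoint ones, $B_i'$, such that the $5B_i'$ cover $\gamma\setminus F$. By Lemma~\ref{lem:chain} for $m_1$, followed by \eqref{eq:stop} and \eqref{eq:local},
\begin{align*}
1&\ls\sum_{v\in\gamma\cap F}m_1(v,\de)^{1/Q}+\sum_im_1(B_i')^{1/Q}\\
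&\ls\sum_{v\in\gamma\cap F}m_1(v,\de)^{1/Q}+2^{k/Q}\sum_{v\in\gamma\cap U_k}m_2(v,\de)^{1/Q}.
\end{align*}
Averaging over $k$ shows that Lemma~\ref{lem:net} applies to a constant multiple of
\[
\rho(v):=m_1(v,\de)^{1/Q}\mathbf 1_F(v)+\frac{m_2(v,\de)^{1/Q}}{N}\sum_{k=1}^N2^{k/Q}\mathbf 1_{U_k}(v).
\]
The sum over $k$ is comparable to its largest term, so its $Q$-th power is at most $C\sum_k2^k\mathbf 1_{U_k}(v)$. With \eqref{eq:weak} we obtain
\[
c\leq\capa_\de(x,r)\ls m_1(P)+N^{1-Q},
\]
with a constant independent of $N$. Since $Q>1$, we can fix $N$ so large that $m_1(P)\gtrsim1$. On $P$ we have $h_j\leq N+C$ for $n\leq j\leq n+M$.
\end{proof}

Fix $c>0$, $L\geq0$ and $M\geq5$, and define
\[
K_n:=\{z:\capa_{2^{-n-M}}(z,2^{-n})\geq c\},\qquad\tau_n(y):=\min\{1,(2^n\dist(y,K_n)-L)_+\},
\]
with $\tau_n\equiv1$ if $K_n$ is empty. Set
\[
T_n:=\tau_1+\dots+\tau_n,\qquad H_n:=h_n-AT_n .
\]
The function $T_n$ is $2^{n+1}$-Lipschitz, and therefore
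\begin{equation}\label{eq:stable}
|H_n(y)-H_n(y')|\leq C(\la)\qquad\text{if }d(y,y')\leq\la2^{-n}.
\end{equation}

\begin{lemma}\label{lem:JN}
Let $n_0\geq0$. Let $\omega$ be a positive Borel function with $\omega(y)\leq\Lambda\omega(y')$ whenever $d(y,y')\leq10(L+4)2^{-n_0}$. Put $\sigma=\omega m_1$ and $D=\max_{n_0\leq n\leq n_0+M}(H_n-H_{n_0})$. Then there is a constant $\kappa>0$ such that
\[
\sigma(\{D>k\})\ls2^{-\kappa k}\sigma(X),\qquad k\geq0.
\]
\end{lemma}

\begin{proof}
Suppose $D(y)>k$, and let $n>n_0$ be the first index with $H_n(y)-H_{n_0}(y)>k$. Then
\[
0<H_n(y)-H_{n-1}(y)\leq A(1-\tau_n(y)).
\]
Hence $H_n(y)-H_{n_0}(y)\leq k+A$, and there is $z\in K_n$ with $d(y,z)<(L+1)2^{-n}$. Proposition~\ref{prop:piece} at $z$ provides a set $P_y\subset B_y:=B(y,(L+4)2^{-n})$ with $\sigma(P_y)\gtrsim\sigma(5B_y)$.

Let $y'\in P_y$. For $n_0\leq j\leq n$, the values of $H_j-H_{n_0}$ at $y$ and $y'$ differ by a bounded amount, by \eqref{eq:stable}. For $n\leq j\leq n_0+M$ we have $h_j(y')\leq h_n(y')+C$ and $T_j\geq T_n$, so $H_j(y')\leq H_n(y')+C$. It follows that $|D-k|<C_1$ on $P_y$, for a constant $C_1$.

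Write $\phi(k)=\sigma(\{D>k\})$. The $5r$-covering lemma applied to the balls $B_y$ gives
\[
\phi(k+C_1)\leq\phi(k)\leq C_2\big(\phi(k-C_1)-\phi(k+C_1)\big).
\]
Thus $\phi(k+C_1)\leq\frac{C_2}{1+C_2}\phi(k-C_1)$, and iteration completes the proof.
\end{proof}

\begin{theorem}\label{thm:quant}
Let $f\in\QS(X)$ and $c>0$. There are $p>Q$ and $C\geq1$ with the following property. Suppose that $M\geq5$, $t>0$ and $\eps:=C(t+1/M)<p-Q$. If $E\subset X\setminus S(c,M,t)$ and $d_E=\dim_HE$, then
\[
\frac{(p-Q-\eps)d_E}{p-d_E}\leq\dim_Hf(E)\leq\frac{p\,d_E}{p-Q-\eps+d_E}.
\]
\end{theorem}

\begin{proof}
Let $m_1,m_2$ be $\mu,\nu$ in either order, normalized to have mass one, and take $L=0$. Write $\dim_i$ for the Hausdorff dimension in the metric $d_{m_i}$. The two asserted inequalities are the two cases of
\begin{equation}\label{eq:goal}
\dim_1E\leq\frac{p\dim_2E}{p-Q-\eps+\dim_2E}.
\end{equation}

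By \eqref{eq:stable}, Lemma~\ref{lem:JN} applies to $\omega=2^{sH_{n_0}}$ with one value of $\Lambda$ for all $0<s\leq1$. Take $s=\min\{1,\kappa/2\}$. Then $\int2^{sD}d\sigma\ls\sigma(X)$, so
\[
\int_X2^{sH_n}dm_1\leq C\int_X2^{sH_{n_0}}dm_1,\qquad n_0\leq n\leq n_0+M.
\]
Since $H_0$ is bounded, we get $\int_X2^{sH_n}dm_1\leq C^{1+n/M}$ for all $n$.

For $y\in E$ we have $T_n(y)\leq2tn$ for all large $n$, because $\tau_j=0$ on $K_j$. By countable stability we may assume that this holds on $E$ for all $n\geq n_1$. Let $\mathcal B_n$ be the family of balls $B(v,2^{1-n})$ that meet $E$, with $v$ in a fixed $2^{-n}$-net of $X$. Put $p=Q(1+s)$, $a_B=m_1(B)^{1/Q}$ and $b_B=m_2(B)^{1/Q}$. These balls have bounded overlap, and $T_n\leq2tn+C$ on them. Thus, for $n\geq n_1$,
\[
\sum_{B\in\mathcal B_n}a_B^pb_B^{Q-p}\ls2^{2sAtn}\int_X2^{sH_n}dm_1\ls2^{\beta n},\qquad\beta:=C(t+1/M).
\]
By \eqref{eq:rev} we have $b_B^\eps\ls2^{-2\beta n}$ with $\eps:=2\beta Q/\alpha$. Consequently
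\[
\Sigma:=\sum_{n\geq n_1}\sum_{B\in\mathcal B_n}a_B^pb_B^{Q-p+\eps}<\infty .
\]

Let $e>\dim_2E$. A subset $U$ of $E$ with $2^{-n-1}<\diam U\leq2^{-n}$ lies in some $B\in\mathcal B_n$, and $b_B\ls\diam_{d_{m_2}}U$. Hence $E$ has covers by arbitrarily small balls from $\bigcup_{n\geq n_1}\mathcal B_n$ with $\sum b_B^e\leq1$. For such a cover and $e'=pe/(p-Q-\eps+e)$, H\"older's inequality gives
\[
\sum a_B^{e'}\leq\Sigma^{e'/p}\Big(\sum b_B^e\Big)^{1-e'/p}\leq\Sigma^{e'/p}.
\]
Since $\diam_{d_{m_1}}B\ls a_B$, we conclude that $\dim_1E\leq e'$. This proves \eqref{eq:goal}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gehring}]
We may assume $c\leq1$. Let $L=8/c$, and let $n_1$ satisfy $L2^{-n_1}\leq1$. For $n\geq n_1$ and $x\in X$, cover $B(x,L2^{-n})$ by a bounded number of balls $B(z,2^{-n})$ centered in it. Each curve of the given family starts in one of these balls and leaves its double. So, for some $z$, the curves from $B(z,2^{-n})$ to $X\setminus B(z,2^{1-n})$ have modulus at least $c'$, with $c'>0$ independent of $x$ and $n$. As $y\mapsto|u|_{1,B(y,\de)}$ is an upper gradient of $u$, we have $\capa_\de(z,2^{-n})\geq c'$ for all $\de$. With the parameters $c'$ and $L$ it follows that $T_n\leq n_1$ for all $n$ and $M$. We may therefore let $M\to\infty$ in Lemma~\ref{lem:JN}. Again $m_1,m_2$ are $\mu,\nu$ in either order.

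(i) By doubling it suffices to treat $B=B(x,2^{-n_0})$. Take $\omega(y)=2^{-2^{n_0}d(x,y)}$. Then $\sigma(X)\ls m_1(B)$, and
\[
G_k:=\Big\{y\in B:\sup_{n\geq n_0}h_n(y)>h_{n_0}(x)+k\Big\}\quad\text{satisfies}\quad m_1(G_k)\ls2^{-\kappa k}m_1(B).
\]
Let $E\subset B$ be Borel. Covering $E\setminus G_k$ by small balls inside an open superset of $E$, and using the $5r$-covering lemma, we find
\[
\frac{m_1(E)}{m_1(B)}\ls2^{-\kappa k}+2^k\frac{m_2(E)}{m_2(B)}.
\]
Optimizing in $k$ gives (i), with $\beta=\kappa/(1+\kappa)$.

(ii) Let $J=\sup_{n\geq0}2^{h_n}$. The choice $n_0=0$, $\omega\equiv1$ gives $m_1(\{J>\la\})\ls\la^{-\kappa}$. Every point of $\{J>\la\}$ is the center of a ball $B\subset\{J>\la/C\}$ with $m_1(B)>\la m_2(B)$. Hence $m_2(\{J>\la\})\ls\la^{-1-\kappa}$, and $J^{1/Q}\in L^p(m_2)$ for $p<Q(1+\kappa)$. Since $d_{m_1}(x,y)\ls J(x)^{1/Q}d_{m_2}(x,y)$, both $f$ and $f^{-1}$ are in $\dot M^{1,p}$.

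(iii) By \cite[Theorems~1.3 and 1.4]{AC}, a continuous $\dot M^{1,p}$ mapping between compact $Q$-regular spaces, with $p>Q$, satisfies the upper bound in \eqref{eq:GV} for each of these dimensions. Apply this to $f$ and to $f^{-1}$.
\end{proof}

\section{Dimension compression at thin scales}\label{sec:thin}

\subsection{A deformation of the metric}
Let $c_0\in(0,1/C_A)$ be a small constant, depending only on $Q$ and $C_A$, that is fixed in the next proof. A \emph{barrier} at $(z,r)$, with resolution $\de\leq r/32$ and slope $\Lambda\geq1$, is a $\Lambda/r$-Lipschitz function $u$ which is admissible for $\capa_\de(z,r)$ and satisfies $\int_X|u|^Q_{1,B(y,\de)}d\mu(y)\leq c_0$.

We use a barrier as follows. We shrink the core of $B(z,r)$ by a very large factor, and stretch the set where $u$ varies so that no shortcuts appear. The stretching requires little mass, and the core supplies it.

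\begin{proposition}\label{prop:deform}
There is $\gamma=\gamma(Q,C_A)>0$ such that the following holds for $\Lambda\geq1$, $0<t\leq1$ and all sufficiently large $N$, depending on $Q,C_A,\Lambda,t$. Suppose that
\[
\de_0=1,\qquad r_k\leq2^{-N}\de_{k-1},\qquad0<\de_k\leq r_k/32\qquad(k\geq1).
\]
Let $Z_k\subset X$ be $6r_k$-separated, and suppose that there is a barrier at $(z,r_k)$ with resolution $\de_k$ and slope $\Lambda$ for each $z\in Z_k$. Set
\[
n_k(x):=\#\{1\leq i\leq k:\dist(x,Z_i)<6r_i\}.
\]
Then there are a $Q$-regular metric $d'$ quasisymmetric to $d$, a constant $C$, and Borel sets $E_k$, each covered by $C2^{-\gamma tk}r_k^{-Q}$ balls of radius $r_k$, such that
\begin{equation}\label{eq:shrink}
\diam_{d'}B(x,\de_k)\leq C2^{-N^2k}\de_k\qquad\text{if }n_k(x)\geq tk\text{ and }x\notin E_k.
\end{equation}
\end{proposition}

\begin{proof}
Put $\theta=2^{-N^3}$ and $A=4\Lambda+2$, and assume $A\leq2^{N/2}$. Fix $a=a(Q,C_A)\in(0,1/8)$ with $\mu(z,3ar)\leq\mu(z,r)/10$ for all $z$ and $r\leq1$.

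\emph{Step 1: the weights.} Let $z\in Z_k$, write $r=r_k$ and $\de=\de_k$, and let $u_z$ be the barrier. Define
\[
G_z(y):=\sup_{y'\in X}|u_z|_{1,B(y',\de/2)}\big(1-2d(y,y')/\de\big)_+ .
\]
Then $|u_z|_{1,B(y,\de/2)}\leq G_z(y)\leq|u_z|_{1,B(y,\de)}$. The function $rG_z$ is bounded by $\Lambda$, is $2\Lambda/\de$-Lipschitz, and vanishes on $B(z,2ar)$ and outside $B(z,3r)$. Choose $1/(ar)$-Lipschitz functions $\varphi_z,\chi_z:X\to[0,1]$ such that
\begin{itemize}
\item $\varphi_z=1$ on $B(z,ar)$ and $\varphi_z=0$ outside $B(z,2ar)$;
\item $\chi_z=1$ on $B(z,r)\setminus B(z,3ar)$, and $\chi_z=0$ on $B(z,2ar)$ and outside $B(z,2r)$.
\end{itemize}
For numbers $\la_z\in[0,1]$, chosen below, set
\[
w_k:=\theta^{\varphi_z}(1+4rG_z+\la_z\chi_z)\quad\text{on }B(z,3r),
\]
and $w_k:=1$ outside these disjoint balls. Let $W_0=1$ and $W_k=w_1\cdots w_k$. We have $\theta\leq w_k\leq A$, and $w_k\geq1$ outside the balls $B(z,2ar)$. Since $u_z=1$ and $G_z=0$ on $B(z,2ar)$,
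\begin{equation}\label{eq:wlower}
w_k\geq1-u_z+4r_kG_z\qquad\text{on }B(z,3r_k).
\end{equation}
The logarithm of any product of distinct weights $w_i$ with $i\leq k$ is $C(N^3+\Lambda)/\de_k$-Lipschitz, where $C=C(Q,C_A)$. So, for large $N$, the function $W_{k-1}^Q$ takes values in some interval $[b,2b]$ on $B(z,3r_k)$.

We choose $\la_z$, by induction on $k$, so that
\begin{equation}\label{eq:mass}
\int_{B(z,3r)}(w_k^Q-1)W_{k-1}^Q\,d\mu=0.
\end{equation}
For $\la_z=0$, the inequality $(1+s)^Q-1\ls s+s^Q$, H\"older's inequality and $\int G_z^Qd\mu\leq c_0$ show that the integral is at most
\[
-\tfrac12b\,\mu(z,ar)+C(Q,C_A)\,b\,c_0^{1/Q}r^Q.
\]
We fix $c_0$ so that this is negative. For $\la_z=1$ the integral is at least $b\mu(z,r)(\frac9{10}-\frac2{10})>0$. By continuity \eqref{eq:mass} has a solution.

In Steps 2 and 3 constants may also depend on $N$ and $\Lambda$. Define
\[
\ell(y,s):=W_k(y)s\quad\text{for }\de_{k+1}<s\leq\de_k,\qquad q(x,y):=\ell(x,d(x,y)),
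\]
with $q(x,x)=0$. The Lipschitz bound for $\log W_k$ gives $q(x,y)\simeq q(y,x)$. From $\theta\leq w_k\leq2^{N/2}$ and $\de_{k}\leq2^{-N}\de_{k-1}$ we obtain
\begin{equation}\label{eq:power}
(s'/s)^{N^2+1}\ls\frac{\ell(y,s')}{\ell(y,s)}\ls(s'/s)^{1/2},\qquad0<s'\leq s\leq1.
\end{equation}

\emph{Step 2: the metric.} Let $d'(x,y)$ be the supremum of $|g(x)-g(y)|$ over all functions $g$ that satisfy $|g(x')-g(y')|\leq q(x',y')$ for all $x',y'$. Then $d'$ is a pseudometric and $d'\leq q$. We claim that $d'\gtrsim q$.

Fix distinct $x_0,x_1$, and let $m\geq0$ satisfy $\de_{m+1}<s:=d(x_0,x_1)\leq\de_m$. Put $g_{m+1}:=(s-d(x_0,\cdot))_+$ and $P_{m+1}:=1$. For $k\geq m+2$ put
\[
g_k:=g_{k-1}+\sum_{z\in Z_k}u_z\cdot(g_{k-1}(z)-g_{k-1}),\qquad P_k:=w_kP_{k-1}.
\]
We show by induction that
\begin{equation}\label{eq:ind}
|g_k(x)-g_k(y)|\leq P_k(x)d(x,y)\qquad\text{if }d(x,y)<\de_k/2.
\end{equation}
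This is clear for $k=m+1$. Assume it for $k-1$, and let $d(x,y)\leq r_k$. If neither point lies in a ball $B(z,2r_k)$, then $g_k=g_{k-1}$ at both points and $w_k(x)\geq1$. Otherwise both lie in one ball $B(z,3r_k)$, and
\begin{align*}
g_k(x)-g_k(y)={}&(1-u_z(x))(g_{k-1}(x)-g_{k-1}(y))\\
&+(u_z(x)-u_z(y))(g_{k-1}(z)-g_{k-1}(y)).
\end{align*}
The inductive hypothesis, applied to the pairs $(x,y)$ and $(x,z)$, yields
\begin{equation}\label{eq:step}
|g_k(x)-g_k(y)|\leq P_{k-1}(x)\big[(1-u_z(x))d(x,y)+4r_k|u_z(x)-u_z(y)|\big].
\end{equation}
If $d(x,y)<\de_k/2$, then $|u_z(x)-u_z(y)|\leq G_z(x)d(x,y)$, so \eqref{eq:wlower} gives \eqref{eq:ind}.

By \eqref{eq:ind} we have $|g_k-g_{k-1}|\leq2r_kP_{k-1}$, and $r_{k+1}P_k\leq r_kP_{k-1}/2$. Hence $g_k$ converges to a function $g$ with
\begin{equation}\label{eq:tail}
|g-g_{k-1}|\leq4r_kP_{k-1},\qquad k\geq m+2.
\end{equation}
In particular $g(x_0)-g(x_1)\geq s-8r_{m+2}\geq s/2$. Step $k$ enlarges the support by at most $2r_k$, so $g=0$ outside $B(x_0,2s)$. The claim will follow from
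\begin{equation}\label{eq:lip}
W_m(x_0)|g(x)-g(y)|\ls q(x,y),\qquad x,y\in X.
\end{equation}
We may assume $x\in B(x_0,2s)$, so that $W_m(x)\simeq W_m(x_0)$. Let $\varrho=d(x,y)>0$. If $\varrho\geq\de_{m+1}/2$, then \eqref{eq:tail} gives $|g(x)-g(y)|\leq2\min\{\varrho,s\}$, and \eqref{eq:lip} follows from \eqref{eq:power}. Otherwise $\de_k/2\leq\varrho<\de_{k-1}/2$ for some $k\geq m+2$, and $P_{k-1}(y)\simeq P_{k-1}(x)$. If $\varrho>r_k$, we use \eqref{eq:ind} and \eqref{eq:tail} for $g_{k-1}$. If $\varrho\leq r_k$, we use \eqref{eq:step}, the slope of $u_z$, and \eqref{eq:tail} for $g_k$. In both cases
\[
|g(x)-g(y)|\ls P_{k-1}(x)\varrho .
\]
Since $W_m(x)P_{k-1}(x)\simeq W_{k-1}(x)$, this proves \eqref{eq:lip}. Thus $d'\simeq q$ is a metric, and it is quasisymmetric to $d$ by \eqref{eq:power}.

\emph{Step 3: the measure.} By \eqref{eq:mass}, the measure $\nu_k:=W_k^Q\mu$ arises from $\nu_{k-1}$ by redistributing mass inside disjoint balls of radius $3r_k$. Let $\nu'$ be a weak limit of a subsequence, and let $\de_{k+1}<s\leq\de_k$. The steps after the $(k+1)$-st move mass by at most $12r_{k+2}<s/4$ in total. Therefore
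\[
\nu_{k+1}(y,s/2)\leq\nu'(y,s)\leq\nu_{k+1}(y,2s).
\]
As $W_{k+1}\simeq W_k(y)$ on $B(y,2s)$, we get $\nu'(y,s)\simeq\ell(y,s)^Q$. By \eqref{eq:power} and $d'\simeq q$, every $d'$-ball centered at $y$ with radius $R\leq\diam_{d'}X$ lies between $B(y,s/C)$ and $B(y,Cs)$, for some $s$ with $\ell(y,s)\simeq R$. So $(X,d',\nu')$ is $Q$-regular.

\emph{Step 4: the exceptional sets.} Let $\Phi_k=\sum_{z\in Z_k}\varphi_z$. Let $\xi_k:X\to[0,1]$ be $1/r_k$-Lipschitz, equal to $1$ on the balls $B(z,6r_k)$, $z\in Z_k$, and zero outside the balls $B(z,7r_k)$. Choose $\beta=\beta(Q,C_A)\in(0,1)$ with $4\beta\mu(z,7r)\leq\mu(z,ar)$ for all $z$ and $r\leq1/7$. Set
\[
\psi_k:=(1+\beta\xi_k)2^{-\Phi_k},\qquad\Psi_k:=\psi_1\cdots\psi_k,\qquad\Psi_0:=1 .
\]
The function $\log\Psi_k$ is $C(Q,C_A)/r_k$-Lipschitz. So, for large $N$, $\Psi_{k-1}$ varies by a factor of at most $2$ on each $B(z,7r_k)$. Also
\[
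\psi_k-1\leq\sum_{z\in Z_k}\big(\beta\mathbf 1_{B(z,7r_k)}-\tfrac12\mathbf 1_{B(z,ar_k)}\big).
\]
It follows that $\int\Psi_kd\mu\leq\int\Psi_{k-1}d\mu\leq\dots\leq\mu(X)$.

Let $\gamma=\frac12\log_2(1+\beta)$ and $E_k:=\{\Psi_k\geq2^{\gamma tk}\}$. Since $\Psi_k$ is comparable to a constant on balls of radius $r_k$, an $r_k$-net of $E_k$ has at most $C2^{-\gamma tk}r_k^{-Q}$ points. Suppose that $n_k(x)\geq tk$ and $x\notin E_k$. From $\Psi_k(x)\geq2^{2\gamma tk}2^{-\sum_{i\leq k}\Phi_i(x)}$ we get $\sum_{i\leq k}\Phi_i(x)>\gamma tk$. Hence
\[
W_k(x)\leq A^k\theta^{\gamma tk}\leq2^{-N^2k}
\]
for large $N$. As $\diam_{d'}B(x,\de_k)\ls W_k(x)\de_k$, this gives \eqref{eq:shrink}.
\end{proof}

\subsection{The proof of Theorem~\ref{thm:dim}}
\begin{proof}[Proof of Theorem~\ref{thm:dim}]
Assume (ii), and let $\dim_HE=Q$. For all $M$ and $t$ the set $E\setminus S(c,M,t)$ has dimension $Q$. By Theorem~\ref{thm:quant},
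\[
\dim_Hf(E)\geq Q\,\frac{p-Q-C(t+1/M)}{p-Q}.
\]
Letting $t\to0$ and $M\to\infty$ gives (i). The same argument works if $\mu(E)>0$ and the sets $S(c,M,t)$ are null.

Suppose that (ii) fails. Then $S:=S(c_0,M,t)$ has dimension $Q$ for some $M$ and $t<1$. We may take $M\geq5$, since $S$ increases with $M$. If $\de=2^{-M}r$ and $\capa_\de(z,r)<c_0$, there is a barrier $u$ at $(z,r)$ with resolution $\de$ and slope $2^{M+1}$. Indeed, an admissible $u$ with integral at most $c_0$ satisfies $|u|^Q_{1,B(y,\de/2)}\,\mu(y,\de/2)\leq c_0$ for all $y$. Hence $|u|_{1,B(y,\de/2)}\leq2/\de$, and $u$ is $2/\de$-Lipschitz because $0\leq u\leq1$.

Let $N\geq M$ be large and $N'=N+M$. For $j\in\{0,\dots,N'-1\}$ put
\[
r_k=2^{-kN'-j},\qquad\de_k=2^{-M}r_k\qquad(k\geq1),
\]
and let $Z_k$ be a $6r_k$-net of $\{z:\capa_{\de_k}(z,r_k)<c_0\}$. Let $S_j$ be the set of points with $n_k(x)\geq tk/2$ for infinitely many $k$. Sorting the scales by their residue modulo $N'$ shows that $S\subset\bigcup_jS_j$. Fix $j$ with $\dim_HS_j=Q$, and apply Proposition~\ref{prop:deform} with $t/2$ in place of $t$. Let $f\in\QS(X)$ be the identity map onto $(X,d')$.

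The covering property of the sets $E_k$ gives
\begin{equation}\label{eq:exc}
\dim_H\Big(\limsup_kE_k\Big)\leq Q-\frac{\gamma t}{2N'}<Q.
\end{equation}
So $E:=S_j\setminus\limsup_kE_k$ has dimension $Q$. Each $x\in E$ satisfies the inequality in \eqref{eq:shrink} for infinitely many $k$. For fixed $k$, the points that satisfy it are covered by $C\de_k^{-Q}$ balls of $d'$-diameter at most $C2^{-N^2k}$. Therefore
\[
\dim_Hf(E)\leq\frac{QN'}{N^2}\leq\frac{2Q}N,
\]
which is at most $\eps$ for large $N$. Enlarging $f(E)$ to a Borel set of the same dimension makes $E$ Borel. In particular (i) fails. If $S$ is not null, we choose $S_j$ not null, and then $\mu(E)>0$.
\end{proof}

\begin{remark}
~
\begin{enumerate}
\item[(i)] The proof shows that one may always take $c=c_0(Q,C_A)$ in Theorem~\ref{thm:dim}.
\item[(ii)] There is also a two-sided criterion. Every $f\in\QS(X)$ satisfies
\[
\dim_HE=Q\iff\dim_Hf(E)=Q\qquad\text{for all }E\subset X
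\]
if and only if $\dim_Hf(S(c_0,M,t))<Q$ for all $f\in\QS(X)$ and all $M,t$. Necessity follows from Theorem~\ref{thm:dim}. For sufficiency, remove $S(c_0,M,t)$ from $E$ and use both bounds in Theorem~\ref{thm:quant}.
\end{enumerate}
\end{remark}

\section{Measure distortion and unrectifiable sets}\label{sec:meas}

We first show that purely unrectifiable sets carry barriers. The resolution may have to be very fine, but the slope stays bounded.

\begin{lemma}\label{lem:width}
There is $\eps_0=\eps_0(Q,C_A)>0$ with the following property. Let $K\subset X$ be compact and purely $1$-unrectifiable, let $r\leq1/3$, and suppose that $\mu(B(z,3r)\setminus K)\leq\eps_0r^Q$. Then for all sufficiently small $\de$ there is a barrier at $(z,r)$ with resolution $\de$ and slope $4$.
\end{lemma}

\begin{proof}
Let $\eps\in(0,1)$. Call a pair $(x,y)$ \emph{cheap} if $d(x,y)<2\de$ and both points are within $\de$ of $K$. Its cost is $\eps d(x,y)/r$ if it is cheap, and $4d(x,y)/r$ otherwise. Let $u(y)$ be the minimum of $1$ and the infimum of the total costs of finite sequences from $X\setminus B(z,2r)$ to $y$. Then $u$ is $4/r$-Lipschitz and vanishes outside $B(z,2r)$. Moreover, $|u|_{1,B(y,\de)}\leq\eps/r$ for $y\in K$. Thus
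\[
\int_X|u|_{1,B(y,\de)}^Q\,d\mu(y)\leq C_A3^Q\eps^Q+4^Q\eps_0\leq c_0,
\]
once $\eps$ and $\eps_0$ are fixed small enough.

It remains to show that $u=1$ on $\overline B(z,r)$ for small $\de$. If not, there are $\de_i\to0$ and sequences from $X\setminus B(z,2r)$ to $\overline B(z,r)$ of length at most $r/\eps$, in which the steps that are not cheap have total length at most $r/4$. Embed $X$ isometrically in a Banach space, join consecutive points by segments, and parametrize by arclength. The closed convex hull of $X$ is compact, so a subsequence converges to a $1$-Lipschitz curve $\sigma:[0,l]\to\overline{\operatorname{conv}}\,X$.

Cheap segments lie within $3\de_i$ of $K$. By Fatou's lemma, $\sigma^{-1}(K)$ omits a subset of $[0,l]$ of measure at most $r/4$. The $1$-Lipschitz function $\|\sigma-z\|$ takes all values in $[r,2r]$, so it maps $\sigma^{-1}(K)$ onto a set of measure at least $3r/4$. Hence $\cH^1(K\cap\sigma([0,l]))>0$, a contradiction.
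\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:meas}]
(ii)$\Rightarrow$(i). Discarding a Borel null set, we may assume that $E$ is purely $1$-unrectifiable. Fix $N$ as in Proposition~\ref{prop:deform}, for $\Lambda=4$ and $t=1/2$. Choose compact sets $K_k\subset E$ with $\mu(E\setminus K_k)\leq2^{-k}$. Given $\de_{k-1}$, the Lebesgue density theorem provides $r_k\leq2^{-N}\de_{k-1}$ such that
\[
F_k:=\{z\in K_k:\mu(B(z,3r_k)\setminus K_k)\leq\eps_0r_k^Q\}\quad\text{has}\quad\mu(K_k\setminus F_k)\leq2^{-k}.
\]
Let $Z_k$ be a $6r_k$-net of $F_k$. It is finite, so Lemma~\ref{lem:width} gives one resolution $\de_k$ for all of its points. Let $f$ be the identity map onto the space $(X,d')$ of Proposition~\ref{prop:deform}, and let $\nu=\cH^Q(f(\cdot))$.

We have $\mu(E_k)\ls2^{-\gamma k/2}$. By the Borel--Cantelli lemma, there is a null set $Z$ such that each $x\in E\setminus Z$ lies in $F_k\setminus E_k$ for all large $k$. For such $x$ we have $n_k(x)\geq k/2$ eventually, so \eqref{eq:shrink} gives $\nu(x,\de_k)/\mu(x,\de_k)\to0$. The $5r$-covering lemma now yields $\nu(E\setminus Z)=0$.

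(i)$\Rightarrow$(ii). We may assume that $\nu(E)=0$, where $\nu=\cH^Q(f(\cdot))$. Set
\[
j(y,s):=\Big(\frac{\nu(y,s)}{\mu(y,s)}\Big)^{1/Q},\qquad g_n(y):=\sup_{i\geq n}\frac{j(y,2^{-i})}{j(y,2^{-n})}.
\]
Then $d_\nu(x,y)\simeq d(x,y)\,j(x,d(x,y))$, and $j(y,s)\to0$ as $s\to0$ for almost every $y\in E$. On a ball $B$ of radius $2^{-n}$, the function $j(\cdot,2^{-n})^Q$ is comparable to $\nu(2B)/\mu(B)$. The $5r$-covering lemma therefore gives $\mu(B\cap\{g_n>\la\})\ls\la^{-Q}\mu(B)$. Summing over a cover of bounded overlap, we get $\mu(\{g_n>\la\})\ls\la^{-Q}$, uniformly in $n$.

Fix $\la>1$ and put $\Theta_n:=g_n\mathbf 1_{\{g_n>\la\}}$. These functions are bounded in $L^{p}(\mu)$ for $1<p<Q$, and $\int\Theta_nd\mu\ls\la^{1-Q}$. By weak compactness and Mazur's lemma, there are finite convex combinations $\widetilde\Theta_i$ of $\{\Theta_n:n\geq i\}$ that converge almost everywhere to a Borel function $\Theta$ with $\int\Theta\,d\mu\ls\la^{1-Q}$. Let $b>0$ be a small constant, independent of $\la$. By the theorems of Egorov and Chebyshev, there is a compact set $F\subset E$ with
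\[
\mu(E\setminus F)\ls b^{-1}\la^{1-Q},
\]
on which $\Theta\leq b$, and on which $\widetilde\Theta_i\to\Theta$ and $j(\cdot,s)\to0$ uniformly. We claim that $F$ is purely $1$-unrectifiable. Taking the union of these sets over a sequence $\la\to\infty$ then proves (ii).

Suppose that $\gamma:K\to F$ is as in \eqref{eq:frag}, with $|K|>0$. For $r=2^{-n}$ let $K^n$ be the set of $t\in K$ such that $|K\cap I|\geq|I|/2$ for every closed interval $I\ni t$ with $|I|\leq r$. These sets are compact and increasing, and $|K\setminus K^n|\to0$. For large $n$, the Lebesgue density theorem shows that at least $|K|/(2r)$ closed dyadic intervals $I_0$ of length $r$ satisfy $|K^n\cap I_0|\geq r/2$.

Fix such an $I_0$, and let $t_0<t_1$ be the extreme points of $K^n\cap I_0$. Then
\[
d_\nu(\gamma(t_0),\gamma(t_1))\simeq r\,j(\gamma(t_0),r).
\]
By uniform convergence of $j$, we have $d_\nu(\gamma(t),\gamma(t'))=o(|t-t'|)$ uniformly on $K$. Using finer and finer partitions of $[t_0,t_1]$ by points of $K^n$, we conclude that
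\[
d_\nu(\gamma(t_0),\gamma(t_1))\leq\sum_Id_\nu(\gamma(\inf I),\gamma(\sup I)),
\]
where $I$ runs over the components of $[t_0,t_1]\setminus K^n$. For every $t\in K\cap I$, doubling gives
\[
d_\nu(\gamma(\inf I),\gamma(\sup I))\ls|I|\,j(\gamma(t),|I|)\ls|I|\,g_n(\gamma(t))\,j(\gamma(t_0),r).
\]
Since the endpoints of $I$ lie in $K^n$, we have $|K\cap I|\geq|I|/2$. Averaging over $t\in K\cap I$ and summing over $I$ therefore gives $r\ls\int_{I_0\cap K\setminus K^n}g_n\circ\gamma\,dt$. Summing over $I_0$, we obtain
\[
|K|\leq C_1\int_{K\setminus K^n}g_n\circ\gamma\,dt\leq C_1\la|K\setminus K^n|+C_1\int_K\Theta_n\circ\gamma\,dt,
\]
where $C_1$ depends only on $X$ and $f$. Passing to convex combinations and to the limit yields $|K|\leq C_1\int_K\Theta\circ\gamma\,dt\leq C_1b|K|$. This is a contradiction for $b=1/(2C_1)$.
\end{proof}

\section{Self-similar spaces and an example}\label{sec:ss}

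We use the theorem of Keith--Laakso \cite[Corollary~1.0.2]{KL} in the form stated in \cite[Theorem~1.5]{BK}: if a complete $Q$-regular space has Ahlfors regular conformal dimension $Q>1$, then one of its weak tangents carries a family of nonconstant curves of positive $Q$-modulus.

\begin{proof}[Proof of Corollary~\ref{cor:ss}]
(i) Let $W$ be such a weak tangent. By self-similarity and the Arzel\`a--Ascoli theorem, every point of $W$ has a neighborhood that embeds bi-Lipschitzly into $X$. Such embeddings change $\cH^Q$ and lengths by bounded factors. Passing to subcurves and using countable subadditivity, we find in some ball $B(x,r_0)\subset X$ a family of positive $Q$-modulus whose curves have diameters bounded below. Self-similarity transfers this family to every ball. As the $Q$-modulus is invariant under scaling, the hypothesis of Theorem~\ref{thm:gehring} holds.

(ii) Let $m$ be the pullback of the measure of a $Q'$-regular space quasisymmetric to $X$, with $Q'<Q$. Then \eqref{eq:rev} holds for $m$, and so does Lemma~\ref{lem:chain} with $Q'$ in place of $Q$. For $\de=2^{-M}r$, Lemma~\ref{lem:net} therefore applies to the weight equal to $C(m(v,\de)/m(x,r))^{1/Q'}$ on $V\cap B(x,2r)$ and to zero elsewhere. It gives
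\[
\capa_\de(x,r)\ls\max_{v\in V\cap B(x,2r)}\Big(\frac{m(v,\de)}{m(x,r)}\Big)^{Q/Q'-1}\ls2^{-\alpha M(Q/Q'-1)}.
\]
For large $M$ this is less than $c_0$, for all $x$ and all $r\leq1$. In the proof of Theorem~\ref{thm:dim} we then have $n_k(x)=k$ and $S_j=X$. The set $E=X\setminus\limsup_kE_k$ has the required properties, by \eqref{eq:exc}.
\end{proof}

\begin{remark}\label{rem:example}
The criteria of Theorems~\ref{thm:dim} and \ref{thm:meas} are different. Let $\Gamma\subset\N$ be infinite. On $Z=\{0,1\}^\N$ put $\pi(\xi)=\sum_i\xi_i2^{-i}$ and
\[
d_Z(\xi,\zeta):=\max\{|\pi(\xi)-\pi(\zeta)|,\,2^{-k(\xi,\zeta)}\},
\]
where $k(\xi,\zeta)$ is the least $k\in\Gamma$ such that $\xi$ and $\zeta$ differ in their first $k$ digits. This is the unit interval, cut open at the dyadic points of the generations in $\Gamma$. The space $X=Z\times Z$, with the maximum metric and the uniform product measure, is $2$-regular and totally disconnected.

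For $k\in\Gamma$, the cylinders of generation $k$ in $X$ have diameter at most $2^{-k}$ and mutual distances at least $2^{-k}$. This rules out a density point of $K$ in \eqref{eq:frag}, so $X$ is purely $1$-unrectifiable. It also shows that $\capa_{2^{-n-2}}(x,2^{-n})=0$ if $n+2\in\Gamma$, by testing with the indicator of the cylinders of generation $n+2$ that meet $\overline B(x,2^{-n})$.

Now suppose that $n\geq3$ and that $\Gamma$ misses $[n-2,n+M+2]$. Let $r=2^{-n}$ and $\de=2^{-n-M}$. Inside a cylinder of generation $n-3$ we have $d_Z\leq\max\{|\pi(\cdot)-\pi(\cdot)|,\de/8\}$. If $u$ is admissible for $\capa_\de(x,r)$, then $\int|u|_{1,B(y,\de)}\geq1$ along horizontal segments of length $2r$ whose second coordinates fill a set of measure at least $r/2$. The Cauchy--Schwarz inequality gives $\capa_\de(x,r)\geq1/4$.

Consequently $X$ satisfies the conditions of Theorem~\ref{thm:dim} if and only if $\Gamma$ has density zero. In that case all the sets $S(1/4,M,t)$ are empty. Every $f\in\QS(X)$ then obeys \eqref{eq:GV} for the Hausdorff dimension, by Theorem~\ref{thm:quant}, and yet some $f\in\QS(X)$ maps a set of full measure to a null set.
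\end{remark}

\begin{remark}
The assumption $Q>1$ cannot be removed from any of the three theorems. For $Q=1$, the interval satisfies the capacity and modulus conditions and has no purely $1$-unrectifiable subset of positive length, but the mappings of \cite{Tuk} violate all the conclusions.
\end{remark}

\end{document}
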